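# Greedy two-choice allocation on the cycle: the square-root gap and the Brownian bridge limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each ball chooses a uniformly random edge of the $n$-cycle and joins its less loaded endpoint. We prove that the expected gap between the largest and smallest loads is $O(\sqrt n)$ after any number of balls. The best previous upper bound was $O(n)$, in equilibrium. We also prove that the rescaled load profile converges to a Brownian bridge. This settles the two conjectures for the cycle recorded by Bansal and Feldheim.

## 1. Introduction

Place $n\ge3$ empty bins on a cycle. Each ball picks a uniformly random edge and joins the less loaded endpoint, with ties broken by a fair coin. Let $H^m$ be the load vector after $m$ balls, and write $\operatorname{gap}h=\max h-\min h$.

**Previous results.** Bansal and Feldheim [BF] record the conjectures that the gap is $\Theta(\sqrt n)$ and that the loads have a Brownian scaling limit. The best known bounds were the following.

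- Peres, Talwar and Wieder [PTW] proved an $O(n\log n)$ bound at all times.
- Olesker-Taylor, Sauerwald and Zanetti [OSZ] proved an $O(n)$ bound in equilibrium.
- Okechukwu [O] proved $\mathbb E\operatorname{gap}H^m\ge c\min\{\sqrt n,(m/n)^{1/4}\}$. That paper also gives $O(\sqrt n\log n)$ over polynomial time horizons for a different, smoothed rule, and leaves the greedy upper bound open.

For the linear model in which the two endpoint loads are averaged, the order $\sqrt n$ is known [ANS, Kr].

**New results.**

**Theorem 1.** For each $p\ge1$ there is $C_p$ such that $\mathbb E(\operatorname{gap}H^m)^p\le C_pn^{p/2}$ for all $n\ge3$ and $m\ge0$.

**Theorem 2.** There is a constant $\kappa\in(0,1]$ with the following property. If $n\to\infty$ and $m/n^3\to\infty$, the linear interpolation of
$$i/n\mapsto n^{-1/2}(H^m_i-H^m_0)$$
converges in law in $C[0,1]$ to $\kappa^{-1/2}\mathbb B$, where $\mathbb B$ is a standard Brownian bridge. Consequently
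$$\mathbb E\operatorname{gap}H^m\sim\sqrt{\pi n/(2\kappa)}.$$

Both theorems also hold in equilibrium. The constant $\kappa$ is the diffusivity of a second-class particle. We do not obtain a closed form for it.

**Method.** Our use of exponential moments and iteration is loosely in the spirit of Kobayashi, Sakuma and Miyazawa [KSM] for the shortest-queue model. They pass to load differences, replace an unsolvable stationary equation by inequalities between exponential moments, and improve a crude tail bound by iteration. Exact asymptotics then come from a positive recurrent background process.

Here the exponential-moment inequality is (7). The iteration, in Section 4, runs through scales rather than through the domain of a transform. Their background process resembles the gradient seen from a second-class particle. No theorem of [KSM] is used.

We borrow several other ideas. The coupling is the basic coupling for deposition models [BS]. Expressing fluctuations through the influence of one ball is also the starting point of [O], which has an averaged form of Lemma 3(c). Lemma 7 is a stochastic analogue of Sturm's zero-number argument [A]. The supersolution in Lemma 10 is in the spirit of [AZ]. Section 6 uses the environment seen from the particle, as in [Ko].

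**Conventions.** The positive absolute constants $c,C$ may change from line to line. We take $n$ large, since for bounded $n$ Lemma 5(a) supplies the equilibrium moments needed for Theorem 1. Sums over $x$ or $e$ with no stated range are over one period. We put $B(x,r)=([x-r,x+r]\cap\mathbb Z)+n\mathbb Z$.

## 2. The coupling

A *profile* is a function $h:\mathbb Z\to\mathbb Z$ whose gradient $\eta_e=h_{e+1}-h_e$ is $n$-periodic. Here $e$ denotes the edge $\{e,e+1\}$. The *slope* of $h$ is $(h_n-h_0)/n$, so load vectors are the profiles of slope $0$. Write $s_e=\operatorname{sgn}\eta_e$ and $\eta(I)=\sum_{e\in I}\eta_e$. Adding a ball at $x$ raises $h$ by one on $x+n\mathbb Z$, and $D_xf(h)$ denotes the resulting change in a function $f$.

For each ordered pair $(i,j)$ of neighbours on the cycle and each $b\in\{0,1\}$, take an independent Poisson clock of rate $1/2$. When it rings, add a ball at $i$ if $h_i<h_j+b$. Vertex $x$ then receives balls at rate
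$$\lambda_x=1+\tfrac12(s_x-s_{x-1})\le2,\qquad\sum_x\lambda_x=n.\tag{1}$$
Thus $h(t)$ is the greedy process run at the times of an independent Poisson process of rate $n$. Its semigroup $P_t$ commutes with shifts and with the reflection $h_i\mapsto h_{-i}$.

Run all profiles with the same clocks, and let $u=h'-h$ be the difference of two of them. A ring of $(i,j,b)$ either leaves $u$ unchanged or moves $u_i$ one unit towards $u_j$. The clocks of an edge $e$ cause such a move at each of its endpoints at rate $|s'_e-s_e|/2$. This has five consequences.

**(C1)** Constant upper and lower bounds on $u$ are preserved.

**(C2)** If $u$ is nondecreasing, it stays so. That is, $\eta\le\eta'$ is preserved.

**(C3)** Fix $\ell\in\mathbb Z$. Call $e$ a *crossing* of level $\ell$ if exactly one of $u_e,u_{e+1}$ exceeds $\ell$, and an *up-crossing* if $u_e\le\ell<u_{e+1}$. A crossing moves only when a clock of its own edge rings, and then by one step. Crossings that meet annihilate, and none is created.

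**(C4)** A disagreement between $\eta$ and $\eta'$ spreads to a neighbouring edge only when a clock of its own edge rings. So if $\eta=\eta'$ initially on $B(x,r+R)$ and $R\ge10t$, they agree on $B(x,r)$ up to time $t$, except with probability $Ce^{-cR}$.

**(C5)** If $\eta'=\eta\pm\mathbf 1_{X+n\mathbb Z}$, this form is preserved. We call $X_t\in\mathbb Z$ a *$\pm$ particle on the background $h$*. It jumps to each neighbour at rate $a_t/2$, where
$$a_t=|\operatorname{sgn}(\eta_{X_t}(t)\pm1)-\operatorname{sgn}\eta_{X_t}(t)|\in\{0,1\}.$$
The particle is *active* when $a_t=1$. It is a martingale with $\langle X\rangle_t=\Lambda_t:=\int_0^ta_r\,dr$.

A particle cannot move while the gradient beneath it is large. Controlling this trapping is the main difficulty.

**Martingales.** Let $G_t$ be $f(h(t))$ or $\int_0^tf(h(r))\,dr$, with $f$ of at most linear growth, and put $g_t(h)=\mathbb E_hG_t$. Then $G_t-g_t(h(0))$ is the terminal value of a compensated jump martingale $M$. A ball at $x$ at time $r$ makes it jump by $D_xg_{t-r}(h(r-))$, so
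$$\langle M\rangle_t=\int_0^t\sum_x\lambda_x\,(D_xg_{t-r})^2(h(r))\,dr.\tag{2}$$
For any compensated jump martingale with jumps bounded by $b$, the inequality $e^z\le1+z+z^2$ for $|z|\le1$ shows that
$$\exp(\theta M-\theta^2\langle M\rangle)\ \text{ is a supermartingale for }|\theta|\le1/b.\tag{3}$$

**One extra ball.** Adding a ball at $x$ creates a $+$ particle at $X_0=x-1$ and a $-$ particle at $Y_0=x$. Let $\zeta$ be the first time that $Y-X\in\{0,n\}$. At time $t$, the difference $u$ is the periodic extension of the indicator of $(X_{t\wedge\zeta},Y_{t\wedge\zeta}]$. For $y\in\mathbb Z$, let $p_t(x,y)$ be the probability that this interval contains $y$. Let $N$ be the total number of jumps of $X$ and $Y$ up to time $\zeta$.

**Lemma 3.** For every initial profile and all $j,r\ge1$:

(a) $\mathbb P(N>j)\le Cj^{-1/2}e^{-cj/n^2}$.

(b) The probability that $X$ or $Y$ reaches distance $r$ from its starting point by time $\zeta$ is at most $C/r$.

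(c) $\sum_{y\in\mathbb Z}p_t(x,y)=1$ and $\sum_{y\in\mathbb Z}(y-x)^2p_t(x,y)\le C(1+t)$.

*Proof.* The length $Y-X$ starts at $1$ and makes fair $\pm1$ steps. This gives the first identity in (c), and (a) is the standard exit estimate for simple random walk.

Let $R_j$ be the value of $|X-X_0|+|Y-Y_0|$ after $j\wedge N$ jumps. It is a submartingale, and $\mathbb ER_j^2\le2\mathbb E(j\wedge N)\le C\sqrt j$. Part (a) and Doob's inequality at $j=\lceil r^2\rceil$ give (b).

With $\nabla f(e)=f(e+1)-f(e)$, Dynkin's formula gives
$$\sum_yp_t(x,y)f(y)-f(x)=\tfrac12\,\mathbb E\int_0^{t\wedge\zeta}\big(a^Y_r\nabla f(Y_r)-a^X_r\nabla f(X_r)\big)dr.\tag{4}$$
For $f(y)=(y-x)^2$, the right side is at most $\mathbb E\sum_{j<N_t}(R_j+1)$, where $N_t$ counts the jumps up to $t\wedge\zeta$. By Cauchy–Schwarz, $\mathbb E[R_j;N>j]\le C$, so the terms with $j\le10t$ contribute at most $C(1+t)$. The other terms contribute at most $C$, since $R_j\le j$ and $N_t$ is dominated by a Poisson variable of mean $2t$. ∎

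## 3. Exponential moments and flux

Fix a large absolute constant $T_0$. The constants in this section and in Lemma 7 do not depend on it. Throughout this section,
$$T_0\le T\le n^{5/2}.$$
An event is *$T$-likely* if it fails with probability at most $\exp(-T^c)$.

Define the flux $J_e(t)=\int_0^ts_e(r)\,dr$. Put $w_T(x)=\sum_{y\in x+n\mathbb Z}\min\{1,T/y^2\}$. Then
$$\sum_xw_T(x)\le C\sqrt T,\qquad\max w_T\le C(1+\sqrt T/n)\le CT^{0.1}.\tag{5}$$

**Lemma 4.** Let $t\le2T$. Let $G$ be either $J_e(t)$ or $\sum_{i\in I}h_i(t)$, where $I\ni e$ is an interval of at most $\sqrt T$ vertices. For every initial profile,
$$|D_x\mathbb E_hG|\le Cw_T(x-e),\qquad\mathbb E_h\exp\big(|G-\mathbb E_hG|/T^{0.8}\big)\le C.$$

*Proof.* For the sum, $D_x\mathbb E_hG=\sum_{k\in\mathbb Z}\sum_{y\in I+kn}p_t(x,y)$. For the flux, choose $f$ with $\nabla f=\mathbf 1_{e+n\mathbb Z}$. By (4),
$$D_x\mathbb E_hJ_e(t)=-2\sum_yp_t(x,y)\,(f(y)-f(x)).$$
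Here $|f(y)-f(x)|$ counts the copies of $e$ between $x$ and $y$. In both cases, Lemma 3(c) and Chebyshev's inequality, applied to each copy of $e$, give the first bound.

By (5), the martingale in (2) has jumps at most $CT^{0.1}$ and bracket at most $CT^{1.6}$. Apply (3) with $\theta=\pm T^{-0.8}$. ∎

For $\rho\in\frac1n\mathbb Z$, let $h^\rho(t)$ be the process started from $\lfloor\rho i\rfloor$, with gradient $\eta^\rho$ and flux $J^\rho$. In particular, $h^0$ starts empty.

**Lemma 5.**

(a) For all $n\ge3$ and $t,z\ge0$, $\ \mathbb P(\operatorname{gap}h^0(t)>z)\le4ne^{-z/(16n)}$.

(b) For $0\le\rho\le2$, $t\le2T$ and all $i$, $\ \mathbb E\exp\big(c|h_i^\rho(t)-\rho i-t|/T^{0.4}\big)\le C$.

*Proof.* Let $L\ge1$ be an integer and $\theta=\pm1/(8L)$. Put $v_i=e^{\theta(h_i^0(t)-t)}$ and $q(t)=\mathbb Ev_0$. By (1) and shift invariance,
$$q'=(e^\theta-1-\theta)\,q-\tfrac12|e^\theta-1|\,\mathbb E|v_1-v_0|\le\theta^2q-\tfrac{|\theta|}4\,\mathbb E|v_1-v_0|.\tag{6}$$
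Write $\bar h_I$ for the average of $h$ over an interval $I$ of $L$ vertices. Take $I\ni0$ and put $\bar q(t)=\mathbb Ee^{\theta(\bar h^0_I(t)-t)}$. The value $v_0$ is at most the minimum of $v$ on $I$ plus its total variation on $I$. The minimum is at most the geometric mean. So $q\le\bar q+L\,\mathbb E|v_1-v_0|$, and (6) gives
$$q'\le\theta^2(2\bar q-q),\qquad\text{whence}\qquad q(t)\le2\sup_{r\le t}\bar q(r).\tag{7}$$

For (a), take $L=n$ and centre by the average load instead of by $t$. The drift of $v_0$ becomes
$$e^{-\theta/n}v_0\big[\lambda_0(e^\theta-1)-n(e^{\theta/n}-1)\big]\le e^{-\theta/n}v_0\big[\lambda_0(e^\theta-1)-\theta\big].$$
So the differential inequality in (7) holds with an extra factor $e^{-\theta/n}$. Now $\bar q=1$, so $q\le2$, and a union bound gives (a).

For (b), take $L=\lceil T^{0.4}\rceil$ and put $\mu_j=\mathbb Eh^\rho_j(t)-\rho j-t$. Since $\lfloor\rho(i+j)\rfloor-\lfloor\rho j\rfloor-\lfloor\rho i\rfloor\in\{0,1\}$, (C1) gives $|\mu_j-\mu_0|\le1$. By (1), the average of $\mu_j$ lies in $[-1,0]$. Hence $|\mu_j|\le3$, and Lemma 4 gives
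$$\mathbb E\exp\big(|\bar h_I^\rho(t)-\rho i-t|/L\big)\le C\qquad(i\in I).$$
With (7), this proves (b) for $\rho=0$.

For $\rho>0$, the difference $h^\rho(t)-h^0(t)$ is nondecreasing by (C2). Its value at $i$ therefore lies between its averages over $(i-L,i]$ and $[i,i+L)$. Hölder's inequality finishes the proof. ∎

Heights increase with time, so a union bound over integer times gives the following. For each $x$ and each $0\le\rho\le2$, it is $T$-likely that
$$|h_i^\rho(t)-\rho i-t|\le T^{0.41}\qquad\text{for all }t\le2T,\ |i-x|\le30T.\tag{8}$$

Part (a) is the crude bound of [PTW]. Every load vector can reach a flat one by repeatedly raising a lowest bin. Together with (a), this shows that load vectors modulo constants have a unique stationary law $\pi_n$, which also satisfies the bound in (a). Since the total rate is constant, $\pi_n$ is stationary for the discrete process too.

Define the mean flux
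$$\phi_T(\rho)=\frac1{nT}\sum_e\mathbb EJ^\rho_e(T).$$

**Lemma 6.** Let $0\le\rho\le\rho'\le2$.

(a) For every profile $h$ of slope $\rho$ and every real $b$,
$$|\mathbb E_hJ_e(T)-T\phi_T(\rho)|\le C\sum_xw_T(x-e)\,(1+|h_x-\rho x-b|).$$

(b) $-CT^{-1/2}\le\phi_T(\rho')-\phi_T(\rho)\le\rho'-\rho+CT^{-1/2}$.

(c) $\phi_T(0)=0$ and $\phi_T(2)\ge1/2$.

(d) If $T'=T^{1.02}\le n^{5/2}$, then $|\phi_{T'}(\rho)-\phi_T(\rho)|\le CT^{-0.02}$.

*Proof.* (a) After adding an integer constant, each shift of $h^\rho(0)$ is within $2$ of $\rho x+b$. Pass from it to $h$ by adding or removing one ball at a time, apply Lemma 4, and average over the shifts.

(b) The profile $h'=h^\rho(0)+h^{\rho'-\rho}(0)$ is within $2$ of $\rho'x$, and its gradient dominates $\eta^\rho$. By (C2), at all times
$$0\le\sum_e(s'_e-s^\rho_e)\le\sum_e(\eta'_e-\eta_e^\rho)=n(\rho'-\rho).$$
Now apply (a) to $h'$.

(c) The first claim follows by reflection. For the second, run the process from the profile $2i$. The quantity $\sum_x(h_x(t)-2x-t)^2$ starts at zero and has drift
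$$n-\sum_es_e(\eta_e-2)\le-n+2\sum_es_e,$$
because $\sum_e|\eta_e|\ge2n$. Its expectation at time $T$ is nonnegative, which gives the claim.

(d) Split $[0,T']$ into blocks of length $T$ and a remainder. Apply (a) at the start of each block, using Lemma 5(b) at scale $T'$. The error is at most $C(T')^{0.4}T^{-1/2}+2T/T'$. ∎

## 4. Iteration through scales

Set
$$T_{k+1}=T_k^{1.02},\qquad A_k=T_k^{0.42},\qquad\delta_k=T_k^{-0.01}.$$
Let $K$ be the first index with $T_K>n^{5/2}$, and put $\rho_K=0$. For $k<K$, let $\rho_k$ be the least nonnegative $\rho\in\frac1n\mathbb Z$ with $\phi_{T_k}(\rho)\ge\delta_k$. Defining the slopes through their flux means that we do not need to know that $\phi_T$ is strictly increasing.

Lemma 6(b,c) and $1/n\le T_k^{-0.4}$ give $\rho_k\le2$ and $\phi_{T_k}(\rho_k)\le2\delta_k$. Lemma 6(d), followed by Lemma 6(b), then gives
$$\phi_{T_k}(\rho_k)-\phi_{T_k}(\rho_{k+1})\ge\tfrac34\delta_k,\qquad\rho_k-\rho_{k+1}\ge\tfrac12\delta_k\qquad(k<K).\tag{9}$$
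For $k=K-1$, use $\phi_{T_k}(0)=0$ in place of Lemma 6(d).

Call a profile *$k$-good at $x$* if
$$|\eta(I)|\le\rho_k|I|+A_k\quad\text{for every finite interval }I\subset B(x,T_k).$$

**Lemma 7.** Let $k<K$ and $T=T_k$. Suppose that $h$ is $(k+1)$-good at $x$. Then it is $T$-likely that
$$\eta^{-\rho_k}(T)\le\eta(T)\le\eta^{\rho_k}(T)\quad\text{on }B(x,10T),\tag{10}$$
and that $h(T)$ is $k$-good at every point of $B(x,9T)$.

*Proof.* The last assertion follows from (10), (8) and the reflection of (8). By reflection, it is enough to prove the upper bound in (10). Write $\rho=\rho_k$, $\rho_+=\rho_{k+1}$, $\Delta=\rho-\rho_+$ and $A=A_{k+1}=T^{0.4284}$.

*Step 1: a nearly linear majorant.* Let $\tilde\eta$ equal $\eta$ on $B(x,T_{k+1})$ and $-\lceil A\rceil$ elsewhere. Then $\tilde\eta(I)\le\rho_+|I|+A$ for every interval $I$. Define
$$q_j=\max_{i\le j}\sum_{i\le e<j}\big(\tilde\eta_e-\eta_e^{\rho_+}(0)\big),\qquad h'=h^{\rho_+}(0)+q.$$
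The sequence $q$ is periodic, $0\le q\le A+1$, and $\eta'\ge\tilde\eta$. By (C2) and (C4), it suffices to show that $\eta'(T)\le\eta^\rho(T)$ on $[x-10T,x+10T]$ is $T$-likely. Equivalently, $u=h'-h^\rho$ should have no up-crossing there at time $T$.

By (C1) and (8), it is $T$-likely that
$$|u_i(t)+\Delta i|\le T^{0.43}\qquad(t\le T,\ |i-x|\le30T).\tag{11}$$
By Lemma 4, Lemma 6(a) and (9), it is also $T$-likely that
$$J'_e(T)-J^\rho_e(T)\le-\tfrac34T^{0.99}+CT^{0.93}\le-\tfrac12T^{0.99}\qquad(|e-x|\le30T).\tag{12}$$

*Step 2: up-crossings are confined.* On (11), an up-crossing $e$ of level $\ell$ with $|e-x|\le29T$ satisfies $|\Delta e+\ell|\le T^{0.43}$. By (9), this confines $e$ to a fixed interval of length at most $4T^{0.44}$.

By (C3), an up-crossing in $[x-10T,x+10T]$ at time $T$ can be traced back to an initial up-crossing $e_0$ of the same level. Its path has nearest-neighbour steps, so it stays in that fixed interval. There are $O(T^2)$ possible pairs $(e_0,\ell)$. Fix one, and let $Z_t$ be the position of this up-crossing.

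*Step 3: a confined up-crossing cannot survive.* Put $L=\lceil T^{0.45}\rceil$ and $z=e_0-L$. Define
$$V_t=\tfrac12\big(J'_z(t)-J_z^\rho(t)\big)+\sum_{z<i\le Z_t}(u_i(t)-\ell),$$
stopped when the crossing is annihilated or $|Z_t-e_0|=L$. At annihilation, $Z$ is the edge where the two crossings meet.

We claim that $V$ is a submartingale. Put $d_e=s'_e-s^\rho_e$. By (1), $u_i$ has drift $(d_i-d_{i-1})/2$. So with $Z$ held fixed, $V$ has drift $d_Z/2$. This is nonnegative because $\eta'_Z>\eta^\rho_Z$. It remains to account for the change in the range of summation when $Z$ moves.

- When $Z$ moves right, $u_{Z+1}$ has just dropped to $\ell$. The added term is $0$.
- When $Z$ moves left, $u_Z$ has just risen to $\ell+1$. The removed term is $1$. Such moves have rate at most $d_Z/2$.

The total drift is therefore nonnegative, as claimed.

The jumps of $V$ have size at most $C(1+L/n)\le CT^{0.05}$ and total rate at most $CL$. So its martingale part has bracket at most $CT^{1.55}$. By (3) with $\theta=-T^{-0.8}$, it is $T$-likely that $V_T-V_0\ge-T^{0.98}$.

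On the other hand, suppose that (11) and (12) hold and that the crossing survives. Every summand in $V$ is then at most $4L$ in absolute value, so
$$V_T-V_0\le-\tfrac14T^{0.99}+CL^2<-T^{0.98}.$$
A union bound over $(e_0,\ell)$ completes the proof. ∎

In the rest of this section, $X$ is a particle or a constant path. It is $T$-likely that $X$ moves at most $9T$ in time $2T$, so Lemma 7 can be iterated along $X$. For $k\le j\le K$, put $t_{kj}=T_k+\dots+T_{j-1}$, with $t_{kk}=0$. Summing the failure probabilities shows that, if $h$ is $j$-good at $X_0$, then
$$\mathbb P\big(h(t_{kj})\text{ is not }k\text{-good at }X_{t_{kj}}\big)\le\exp(-T_k^c).\tag{13}$$

**Proposition 8.** Let $h$ be a load vector with $\operatorname{gap}h\le\min\{n^{1.01},t^{0.4}\}$. For every $k\le K$,
$$\mathbb P\big(h(t)\text{ is not }k\text{-good at }X_t\big)\le\varepsilon_k:=\exp(-T_k^c).$$

*Proof.* Let $j\ge k$ be the least index such that $t\le2T_j$ or $j=K$. If $j>k$, then $t>2T_{j-1}\ge t_{kj}$. So in all cases $t'=t-t_{kj}\ge0$. By (C1),
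$$\operatorname{gap}(h(t')-h^0(t'))\le\operatorname{gap}h.$$
If $j<K$, then $\operatorname{gap}h\le(2T_j)^{0.4}$, and (8) makes it $T_j$-likely that $h(t')$ is $j$-good at $X_{t'}$. If $j=K$, the same follows from Lemma 5(a), because $A_K>n^{1.05}$ and $T_K\le n^{2.55}$. Now apply (13). ∎

We will use the following elementary fact.

**(A)** If a particle sits at an edge $e$ with $|\eta_e|\le b$, then with probability at least $c_b>0$ it stays there for one unit of time and is active throughout the second half of that unit.

To see this, require that in the first half the lower endpoint of $e$ receives balls until the particle first becomes active. Require also that no other clock on $e-1,e,e+1$ rings during the unit.

**Lemma 9.** There is $c_0>0$ such that, for $k<K$ and every particle on any background,
$$\mathbb E\Lambda_{T_k}\ge c_0\int_0^{T_k/2}\mathbb P\big(h(t)\text{ is }k\text{-good at }X_t\big)\,dt.$$
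Moreover, $\rho_k\le C\delta_k$.

*Proof.* Suppose that $h(t)$ is $k$-good at $X_t$. By (13), with probability at least $1/2$ the gradient beneath the particle at time $t+t_{0k}$ is at most $2+A_0$ in absolute value. By (A), the expected active time in the following unit interval is bounded below. Integrate over $t$ and use $t_{0k}+1\le T_k/2$.

For the second claim, pass from $\eta^0(0)$ to $\eta^{\rho_k}(0)$ by adding $n\rho_k$ positive particles one at a time. Each raises $\sum_eJ_e(T_k)$ by its own $\Lambda_{T_k}$. By (C2), every intermediate background gradient stays between $\eta^0$ and $\eta^{\rho_k}$. So by (8), at each time $t\le T_k/2$ the background is $k$-good at its particle with probability at least $1/2$. Hence
$$2\delta_k\ge\phi_{T_k}(\rho_k)\ge c_0\rho_k/4.\qquad∎$$

## 5. Proof of Theorem 1

Call a quantity *negligible* if it is at most $\exp(-n^c)$. Let $\tau=T_{k_*}$ be the first scale exceeding $n^{0.01}$, so that $\tau\le n^{0.011}$. Put $c_1=c_0/4$.

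A load vector is *mobile* if $\mathbb E\Lambda_\tau\ge c_1\tau$ for particles of both signs and all starting edges. By Lemma 9, a load vector $h$ that is not mobile satisfies
$$\frac2\tau\int_0^{\tau/2}\mathbb P_h\big(h(r)\text{ is not }k_*\text{-good at some point}\big)\,dr\ge\frac12.$$
The Markov property and Proposition 8 therefore give
$$\mathbb P_h(h(t)\text{ is not mobile})\le2n\varepsilon_{k_*}\qquad\text{if }\operatorname{gap}h\le\min\{n^{1.01},t^{0.4}\}.\tag{14}$$
This is negligible. Letting $t\to\infty$ shows that $\pi_n(\text{not mobile})$ is negligible too.

Given $t$, call the times $t-j\tau\in[t/4,t]$, $j\in\mathbb Z$, *grid times*. Let $\beta_t(h)$ be the probability that the process started from $h$ is not mobile at some grid time.

**Lemma 10.** There is $\alpha\in(0,1/4)$ such that the following holds. Add one ball anywhere to a load vector $h$. For $t\ge\tau^2$, $r\ge\tau$ and $z\in\mathbb Z$,
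$$\mathbb P(\zeta>t)\le Ct^{-1/2}e^{-ct/n^2}+\beta_t(h),\tag{15}$$
$$\mathbb P\big(\zeta>t,\ X_t\text{ or }Y_t\in B(z,r)\big)\le Ct^{-1/2}e^{-ct/n^2}\Big(\frac r{\sqrt t\wedge n}\Big)^{2\alpha}+\beta_t(h).\tag{16}$$

*Proof.* Let $X$ and $Y$ continue after $\zeta$ as separate particles on the background $h$. Put $q=\lfloor\min\{t/2,n^2\}/\tau\rfloor$ and $t'=t-q\tau\ge t/2$.

From a mobile state, the number of jumps of $X$ in time $\tau$ has mean at least $c_1\tau$ and second moment at most $2\tau^2$. By Paley–Zygmund, it is at least $c_1\tau/2$ with probability bounded below. There are at least $t/(4\tau)-1$ grid steps before $t'$, so
$$\mathbb P(\zeta>t',\text{ mobile at all grid times before }t')\le\mathbb P(N>ct)+e^{-ct/\tau}\le Ct^{-1/2}e^{-ct/n^2}.\tag{17}$$
The last step uses Lemma 3(a) and $t/\tau\ge\max\{\sqrt t,t/n^2\}$. This proves (15). In (16) we may therefore assume $r\le\sqrt t\wedge n$.

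Put $\alpha=c_1/16$, $W(y)=(1+y^2/8)^{-1}$ and $\Phi(v,y)=v^{-\alpha}W(y/\sqrt v)$. For $\sigma^2\in[c_1,1]$,
$$\frac y2W'+\frac{\sigma^2}2W''=-\frac{y^2+\sigma^2}8W^2+\frac{\sigma^2y^2}{16}W^3\le-\frac{c_1}8W.$$
Hence $-\partial_v\Phi+\frac{\sigma^2}2\partial_y^2\Phi\le-\alpha\Phi/v$. We also have $|\partial_v^i\partial_y^j\Phi|\le Cv^{-i-j/2}\Phi$ for $i+j\le3$, and $\Phi(v',y+\xi)\le C(1+\xi^2)\Phi(v,y)$ for $1\le v-1\le v'\le v$.

Let $\xi$ have mean zero, variance in $[c_1,1]$ and $\mathbb E|\xi|^5\le C$. Taylor's formula gives, for $v\ge\tau$,
$$\mathbb E\Phi(v-1,y+\xi)\le(1-\alpha/v+Cv^{-3/2})\,\Phi(v,y)\le\Phi(v,y).$$

Fix $z'\in z+n\mathbb Z$. Set $M_j=(X_{t'+j\tau}-z')/\sqrt\tau$ and $v_j=r^2/\tau+q-j$. By mobility and (3), an increment of $M$ from a mobile state satisfies the conditions on $\xi$. So $\Phi(v_j,M_j)$, set to zero after the first non-mobile grid time, is a supermartingale.

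Given the past at $t'$, the probability that $|X_t-z'|\le r$ and that all remaining grid states are mobile is therefore at most
$$\tfrac98\,(v_q/v_0)^\alpha\,W(M_0/\sqrt{v_0}).$$
Here $v_q/v_0\le Cr^2/(t\wedge n^2)$. The sum of the last factor over $z'$ is bounded, since $v_0\tau\le2n^2$. The same argument applies to $Y$. Multiplying by (17) gives (16). ∎

A load vector of gap $G$ is reached from a flat one by adding at most $nG$ balls, through vectors of gap at most $G$. Each ball contributes at most $\mathbf 1_{\{\zeta>t\}}$ to the gap of the difference at time $t$. So for $n^2\le t\le n^3$ and $G=\operatorname{gap}h\le\min\{n^{1.01},(t/4)^{0.4}\}$, (14) and (15) give
$$\mathbb E\operatorname{gap}\big(h(t)-h^0(t)\big)\le CGe^{-ct/n^2}+\exp(-n^c).\tag{18}$$

**Proposition 11.** If $i$ and $j$ are at distance $d\ge1$ on the cycle, then for every $p\ge1$,
$$\mathbb E_{\pi_n}|h_i-h_j|^p\le C_p\big(n(d/n)^\alpha\big)^{p/2}.$$

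*Proof.* Let $f=h_i-h_j$. Run the stationary process for time $n^3$ and write
$$f(h(n^3))=P_{n^3}f(h(0))+M.$$
Since $\mathbb Ef(h^0(t))=0$, (18) and Lemma 5(a) show that $|P_{n^3}f(h(0))|\le1$ outside an event of negligible probability.

An extra ball at $x$ changes $f$ at time $t$ only if its interval covers exactly one of $i,j$ modulo $n$. In that case $\zeta>t$, one endpoint lies in $B(i,d)$, and one endpoint has travelled at least $\operatorname{dist}(x,\{i,j\})$.

Let $b_t(h)$ be the right side of (16) with $r=d+\tau$, and put $b_t=1$ for $t<\tau^2$. By Lemma 3(b),
$$|D_xP_tf|\le\min\Big\{1,\ b_t,\ \frac C{1+\operatorname{dist}(x,\{i,j\})}\Big\},\qquad\text{so}\qquad\sum_x(D_xP_tf)^2\le Cb_t.$$
Integrating in (2) gives
$$\langle M\rangle\le C\tau^2+Cn(r/n)^{2\alpha}+C\int_{\tau^2}^{n^3}\beta_t(h(n^3-t))\,dt.$$
By stationarity, the last integral has negligible expectation. Also $r/n\le2\sqrt{d/n}$. So $\langle M\rangle\le V:=Cn(d/n)^\alpha$ outside an event of negligible probability.

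By (3), $\mathbb E[e^{|M|/\sqrt V};\langle M\rangle\le V]\le2e$. This gives the required moment bound outside the exceptional events. On those events, use Cauchy–Schwarz and Lemma 5(a). ∎

Take $p>2/\alpha$. Kolmogorov's continuity theorem now shows that, under $\pi_n$, the linear interpolations of $i/n\mapsto n^{-1/2}(h_i-h_0)$ are tight in $C[0,1]$, and that
$$\mathbb E_{\pi_n}(\operatorname{gap}h)^p\le C_pn^{p/2}.\tag{19}$$
Smaller $p$ follow by Jensen's inequality.

Finally, couple two discrete processes by using the same edges and the same tie-breaking coins. If $h\le h'$, $h_i=h'_i$, and $h$ sends the ball to $i$, then so does $h'$. The coupling therefore preserves order. It also commutes with adding constants, so we have:

**(D)** In this coupling, the gap of the difference never increases.

Couple $H^m$ with a stationary copy $\tilde H^m$. By (D),
$$\operatorname{gap}H^m\le\operatorname{gap}\tilde H^m+\operatorname{gap}\tilde H^0.$$
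Theorem 1 follows from (19). ∎

## 6. The diffusivity of a particle

Let $\mathcal H_n$ be the set of load vectors of gap at most $n^{0.6}$. Regard gradients as points of $\mathbb Z^{\mathbb Z}$, with shifts $S_x$. Independent clocks on all edges of $\mathbb Z$ define the infinite system by the usual graphical construction. A function is *local* if it depends on finitely many coordinates.

**Lemma 12.** There is a shift-invariant, shift-ergodic probability measure $\nu$ on $\mathbb Z^{\mathbb Z}$ such that, for bounded local $f$,
$$\frac1n\sum_x\mathbb E_hf(S_x\eta(t))\to\nu(f)\qquad(n\to\infty),$$
uniformly over $h\in\mathcal H_n$ and $t\ge2n^{1.5}$.

*Proof.* Fix $k$, and start fresh copies of $h^{-\rho_k}$, $h^0$ and $h^{\rho_k}$ at time $t-T_k$. Their gradients are ordered, and the two outer gradients differ by $2\rho_k$ on average over the edges. By Proposition 8 and (10), $\eta_x(t)$ lies between the outer gradients except with probability $C\varepsilon_k$. By Lemma 9, the expected fraction of edges where $\eta(t)$ differs from the middle gradient is thus at most $C(\delta_k+\varepsilon_k)$.

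Let $\nu_k$ be the law at time $T_k$ of the infinite system started from the zero gradient. By the finite propagation speed in (C4), the law of the middle gradient converges locally to $\nu_k$ as $n\to\infty$. So if $f$ depends on $l$ coordinates, the average in the lemma is within
$$Cl\|f\|_\infty(\delta_k+\varepsilon_k)+o(1)$$
of $\nu_k(f)$.

It follows that the finite marginals of $\nu_k$ are Cauchy in total variation. Their limit $\nu$ satisfies the stated convergence, and $|\nu(f)-\nu_k(f)|\le Cl\|f\|_\infty(\delta_k+\varepsilon_k)$. This bound does not depend on where the $l$ coordinates lie. Each $\nu_k$ is spatially mixing, being a factor of independent clocks. Hence $\nu$ is mixing too. ∎

**Proposition 13.** There is $\kappa\in(0,1]$ such that, for each fixed $t>0$,
$$n^{-2}\,\mathbb E\sup_{r\le tn^2}|\Lambda_r-\kappa r|\to0,$$
uniformly over initial backgrounds in $\mathcal H_n$ and over particles.

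*Proof.* By reflection it suffices to treat $+$ particles. Since $\Lambda$ is monotone, it suffices to treat the single time $U=tn^2$, for every $t$. Take any sequence of initial conditions.

Let $\omega(r)=S_{X_r}\eta(r)$ be the gradient seen from the particle. Let $\hat P_r$ be the semigroup of this process in the infinite system. By finite propagation speed, for bounded local $f$, the function $\hat P_rf$ is a uniform limit of local functions. For the same reason, its analogue on the cycle differs from it by $o(1)$ uniformly.

*Step 1: invariant limits.* Let $Q_n$ be the law of $\omega$ at a uniform time in $[0,U]$. Proposition 8 applies after time $n^{1.5}$, so the $Q_n$ are tight. Shifting the time interval by a fixed amount changes $Q_n$ by $o(1)$ in total variation. Hence every subsequential limit $Q$ is invariant for $\hat P$.

*Step 2: $Q\ll\nu$.* A left jump of the particle is a ball received only by the perturbed profile. A right jump from $e$ is a ball at $e+1$ received only by the background. We may therefore generate the background first, and then move the particle as follows. While active at $e$:

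- it jumps left at the rings of a private clock of rate $1/2$;
- when the background receives a ball at $e+1$, it jumps right with probability $1/(2\lambda_{e+1})$, using a private coin.

Activity and rates are evaluated just before the jump. Note that $\lambda_{e+1}\ge1/2$ when the particle is active.

Let $X,X'$ be two copies with the same starting point and independent private randomness. Let $D\in\{0,\dots,n-1\}$ be their difference modulo $n$. When $D\ne0$, they never jump simultaneously and $D(n-D)$ has drift at least $-2$. When $D=0$, the private left jumps give it drift at least $(n-1)a_r$. Since $D(n-D)\le n^2/4$,
$$\mathbb E\int_0^{U+1}a_r\mathbf 1_{\{D_r=0\}}\,dr\le C_tn.$$
The argument for (A) applies to the two copies together, so for every $b$,
$$\int_0^U\mathbb P\big(D_r=0,\ |\eta_{X_r}(r)|\le b\big)\,dr\le C_{t,b}\,n.$$

Let $\mu_r(x)$ be the conditional probability that $X_r\equiv x$ modulo $n$, given the background path. The last integrand equals $\mathbb E\sum_x\mu_r(x)^2\mathbf 1_{\{|\eta_x(r)|\le b\}}$. So for bounded local $f\ge0$, Cauchy–Schwarz gives
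$$\begin{aligned}Q_n(f;|\omega_0|\le b)&=\frac1U\int_0^U\mathbb E\sum_x\mu_r(x)\mathbf 1_{\{|\eta_x(r)|\le b\}}f(S_x\eta(r))\,dr\\&\le C_{t,b}\Big(\frac1{nU}\int_0^U\sum_x\mathbb Ef(S_x\eta(r))^2\,dr\Big)^{1/2}.\end{aligned}$$
By Lemma 12, $Q(f;|\omega_0|\le b)\le C_{t,b}\,\nu(f^2)^{1/2}$. This extends by approximation to indicators of Borel sets. Letting $b\to\infty$ gives $Q\ll\nu$.

*Step 3: the constant.* Let $a(\omega)=\mathbf 1_{\{\omega_0\in\{-1,0\}\}}$ and $g_R=R^{-1}\int_0^R\hat P_ra\,dr$. By Birkhoff's theorem and bounded convergence, $g_R$ converges $Q$-almost surely as $R\to\infty$. By Step 2, it converges on a set of positive $\nu$-measure.

We claim that $g_R(\eta)-g_R(S_1\eta)\to0$ for every $\eta$. First, every particle in the infinite system jumps infinitely often. Indeed, by (1), a nonzero $|\eta_e|$ decreases at rate at least $1$ and increases at rate at most $1$. So $\eta_e$ visits $0$ at arbitrarily large times. Each visit gives a particle at $e$ a chance, bounded below, to jump.

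Now start $+$ particles at $0$ and $1$, on the same background and with the same clocks. They do not jump simultaneously before meeting, and they stay together afterwards. Their distance is a nonnegative integer-valued martingale, so it is eventually constant. They must therefore meet, which proves the claim.

Thus both the convergence set of $g_R$ and the limit are shift-invariant. By ergodicity, $g_R\to\kappa$ $\nu$-almost surely, for a constant $\kappa\in[0,1]$ determined by $\nu$. By Step 2, the same holds $Q$-almost surely for every limit $Q$.

*Step 4: conclusion.* For fixed $R$,
$$\Lambda_U=\int_0^U\frac{\Lambda_{r+R}-\Lambda_r}R\,dr+O(R).$$
Given the past at time $r$, the integrand has mean $g_R(\omega(r))+o(1)$. The centred integrands are bounded, and are orthogonal at times more than $R$ apart. Their integral therefore has second moment $O(RU)$. Along a subsequence with $Q_n\to Q$, we obtain
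$$\limsup_n\mathbb E|\Lambda_U/U-\kappa|\le Q(|g_R-\kappa|).$$
The right side tends to zero as $R\to\infty$. Finally, (14) gives $\mathbb E\Lambda_{n^2}\ge cn^2$, so $\kappa>0$. ∎

## 7. Proof of Theorem 2

For a trigonometric polynomial $F$ on $\mathbb R/\mathbb Z$ with mean zero, put
$$Z_F(h)=n^{-3/2}\sum_xF(x/n)\,h_x.$$
For large $n$, this is unchanged by adding a constant to $h$. Let $F_t$ solve $\partial_tF_t=\frac\kappa2F_t''$ with $F_0=F$.

**Lemma 14.** For fixed $t>0$, $\ \mathcal R:=P_{tn^2}Z_F-Z_{F_t}\to0$ in $\pi_n$-probability.

*Proof.* By linearity, take $F(y)=e^{2\pi\mathrm iky}$ with $k\ne0$. Put $\gamma=1-\cos(2\pi k/n)\sim2\pi^2k^2/n^2$. For any particle, $e^{\gamma\Lambda_r}F(X_r/n)$ is a martingale, bounded uniformly in $n$ for $r\le tn^2$. So by Proposition 13,
$$\mathbb E\big[e^{\gamma\kappa\sigma}F(X_\sigma/n)\big]=F(X_0/n)+o(1),\tag{20}$$
uniformly over initial backgrounds in $\mathcal H_n$ and stopping times $\sigma\le tn^2$.

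Raise $h\in\mathcal H_n$ by one on an arc $(X_0,Y_0]$. As with a single ball, the endpoints move as particles until they meet modulo $n$, at a time $\zeta$. Summing a geometric series shows that the difference in $Z_F$ is
$$b_n\big(F(Y/n)-F(X/n)\big),\qquad\text{with a constant }b_n=O(n^{-1/2}).$$
It vanishes from time $\zeta$ on. Apply (20) to both endpoints with $\sigma=\zeta\wedge tn^2$. This shows that raising an arc changes $\mathcal R$ by $o(n^{-1/2})$, uniformly.

Fix $\epsilon>0$. By the tightness proved in Section 5, there is $L=L(\epsilon)$ such that the following holds with $\pi_n$-probability at least $1-\epsilon$: the gap of $h$ is at most $L\sqrt n$, and $h$ oscillates by at most $\epsilon\sqrt n$ on each of $L$ nearly equal arcs. Let $\tilde h$ equal the minimum of $h$ on each arc. By (C1), $|\mathcal R(h)-\mathcal R(\tilde h)|\le2\epsilon$.

The vector $\tilde h$ is obtained from a flat one by raising at most $L^2\sqrt n$ arcs, staying in $\mathcal H_n$ throughout. Since $\mathcal R$ vanishes on flat vectors, $\mathcal R(\tilde h)=o(1)$. As $\epsilon$ is arbitrary, the lemma follows. ∎

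**The equilibrium limit.** Let $F$ be real and $0<\epsilon<1$. In the stationary process, Lemma 14 gives
$$Z_F(h(\epsilon n^2))=Z_{F_\epsilon}(h(0))+M+o_{\mathbb P}(1),\tag{21}$$
where $M$ is the terminal value of the martingale in (2). By Lemma 3(c), for $r\le\epsilon n^2$ and large $n$,
$$D_xP_rZ_F=n^{-3/2}\sum_yp_r(x,y)F(y/n)=n^{-3/2}\big(F(x/n)+O(\sqrt\epsilon)\big).$$
By (1) and summation by parts, $\sum_x\lambda_xF(x/n)^2=n\|F\|_2^2+O(1)$. Therefore, with deterministic error bounds depending on $F$,
$$\langle M\rangle=\epsilon\|F\|_2^2+O(\epsilon^{3/2})+o(1).$$
By (3), $\mathbb E[|M|^3\mid h(0)]=O(\epsilon^{3/2})$ for large $n$. Taylor's formula then gives
$$\mathbb E[e^{\mathrm iM}\mid h(0)]=1-\tfrac\epsilon2\|F\|_2^2+O(\epsilon^{3/2})+o(1).\tag{22}$$

Let $\Xi$ be any subsequential limit in $C[0,1]$ of the rescaled stationary profile. Put $\psi(t)=\mathbb E\exp(\mathrm i\int_0^1F_t\,\Xi)$. Applying (21) and (22) to $F_t$, and using stationarity, we get
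$$\psi(t)=\psi(t+\epsilon)\big(1-\tfrac\epsilon2\|F_t\|_2^2\big)+O(\epsilon^{3/2}).$$
Since $\psi$ is continuous, it follows that $\psi'=\frac12\|F_t\|_2^2\,\psi$. Also $\psi(t)\to1$ as $t\to\infty$. Hence
$$\psi(0)=\exp\Big(-\frac12\int_0^\infty\|F_t\|_2^2\,dt\Big)=\exp\Big(-\frac1{2\kappa}\sum_{k\ne0}\frac{|\hat F(k)|^2}{(2\pi k)^2}\Big).$$
This equals $\mathbb E\exp(\mathrm i\kappa^{-1/2}\int_0^1F\,\mathbb B)$. A continuous periodic function vanishing at $0$ is determined by its nonconstant Fourier coefficients. So $\Xi$ has the law of $\kappa^{-1/2}\mathbb B$.

**A fixed number of balls.** Call two random load vectors *close* if they can be coupled so that the gap of their difference is $o_{\mathbb P}(\sqrt n)$. It remains to show that $H^m$ is close to a sample from $\pi_n$ when $m/n^3\to\infty$. By (D) and stationarity, this property persists when $m$ is increased. So we may assume $m\le n^4/2$.

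Put $t=m/n+n^{1.1}\le n^3$. By (18) and (19), $h^0(t)$ is close to a sample from $\pi_n$. Moreover, $h^0(t)$ has the law of $H^{m'}$, where $m'$ is an independent Poisson variable of mean $nt$. With probability tending to one, $0\le m'-m\le2n^{2.1}$.

On this event, couple the last $m$ steps of $H^{m'}$ with the $m$ steps of $H^m$. By (D), the gap of the difference is at most the gap after the first $m'-m$ steps. By (8) with $T=2n^{1.1}$,
$$\max_{j\le2n^{2.1}}\operatorname{gap}H^j=O_{\mathbb P}(n^{0.451}).$$
So $H^m$ is close to $H^{m'}$, and the convergence in law follows.

Finally, $\mathbb E(\max\mathbb B-\min\mathbb B)=\sqrt{\pi/2}$, and Theorem 1 gives uniform integrability. This yields the asymptotic formula for the expected gap. ∎
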